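\documentclass{amsart}
\usepackage{amsfonts,amssymb,mathtools}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[theorem]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\A{\mathcal{A}}
\def\W{\mathcal{W}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Topological mixing of the Euler flow]{On the topological mixing of the two-dimensional Euler flow in the energy norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the incompressible Euler equation on the flat two-dimensional torus is topologically mixing in the $L^2$-norm on every level set of energy and momentum. For any two velocity fields on such a level set and any sufficiently large time, a smooth solution of the unforced equation starts near the first field and is near the second one at that time. In particular, every non-constant steady flow is unstable in $L^2$, and every $L^2$-continuous conserved quantity is a function of energy and momentum.
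\end{abstract}

\maketitle

\section{Introduction}

Arnold \cite{Arnold} discovered that the motions of an ideal fluid are the geodesics of the kinetic energy metric on the group of volume preserving diffeomorphisms (see also \cite{EM}). In Eulerian coordinates the geodesic equation is the Euler equation
\begin{equation}\label{eq:euler}
u_t+(u\cdot\nabla)u=-\nabla{\rm p},\qquad\Div u=0 .
\end{equation}
Sun and Topalov \cite{ST} carried this framework over to almost periodic diffeomorphisms of $\R^n$, where the energy is replaced by its average over space. They studied the exponential maps near the identity, and noted that almost periodic solutions of \eqref{eq:euler} conserve the averaged energy.

In this paper we consider the long time behavior of the geodesic flow, measured in the norm of the Riemannian metric itself. We work on $\T^2=\R^2/\Z^2$, where smooth solutions exist for all time. They preserve the sets
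\[
\Sigma_{c,E}:=\Big\{u\in L^2(\T^2,\R^2)\,\Big|\,\Div u=0,\ \int u\,dx=c,\ \int|u|^2\,dx=E\Big\}.
\]
In norms that control the vorticity there are many other restrictions on the motion. The vorticity is only rearranged, and this leads to Arnold's stable steady flows \cite{AK}. Shnirelman \cite{Sh} proposed that in the energy norm no restriction survives except energy and momentum. He obtained results of this kind for parallel flows, which he perturbed by an external force that is small in $L^1_tL^2_x$. Our main result confirms this picture on the torus for arbitrary velocity fields and with no force. We denote the $L^2$-norm by $\|\cdot\|_2$.

\begin{theorem}\label{th:main}
For any $u_0,u_1\in\Sigma_{c,E}$ and any $\varepsilon>0$ there exists $T_0>0$ such that for every $T\ge T_0$ there is a $C^\infty$-smooth solution $u$ of \eqref{eq:euler}, lying in $\Sigma_{c,E}$, with
\[
\|u(0)-u_0\|_2<\varepsilon\qquad\text{and}\qquad\|u(T)-u_1\|_2<\varepsilon .
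\]
\end{theorem}

\begin{coro}\label{coro:main}
\begin{itemize}
\item[(i)] Every non-constant steady solution on $\T^2$ is Lyapunov unstable in $L^2$ under smooth perturbations of the initial data, even modulo translations.
\item[(ii)] An $L^2$-continuous functional on divergence free fields that is non-increasing along smooth solutions is a function of energy and momentum.
\item[(iii)] For any smooth $u_0,u_1\in\Sigma_{c,E}$ and $\varepsilon>0$ there are $T>0$ and a smooth force $f$ with $\int_0^T\|f\|_2\,dt<\varepsilon$ that transfers $u_0$ exactly to $u_1$.
\end{itemize}
\end{coro}

\begin{coro}\label{coro:ap}
Let $u_0,u_1$ be divergence free almost periodic fields on $\R^2$ with Fourier exponents in $2\pi\mathbb{Q}^2$, equal mean values and equal averaged energies. Then for any $\varepsilon>0$ and all large $T$ there is a smooth periodic solution that is $\varepsilon$-close in the averaged energy norm to $u_0$ at $t=0$ and to $u_1$ at $t=T$.
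\end{coro}

To our knowledge, flexibility of this kind was previously known only for weak solutions \cite{DS}, or with boundary controls and forces that are not small \cite{Coron,AS}. In topologies that control the vorticity, smooth solutions display wandering and failure of mixing instead \cite{Nad,KKP}. We refer to \cite{KMS} for a survey.

\begin{remark}
The solutions in Theorem \ref{th:main} have very concentrated vorticity, and $T_0$ is very large. Thus there is no conflict with Arnold's stability theorems or with the stability of smooth solutions on bounded time intervals. We do not treat almost periodic fields with general Fourier exponents.
\end{remark}

The proof has three steps. In Section \ref{sec:pseudo} we replace $u_0$ and $u_1$ by systems of point vortices and join them, using Poincar\'e recurrence, by a curve that solves the vortex equations up to a small error. Surplus energy is stored along the way in one small cluster of vortices. In Section \ref{sec:shadow} we add a single tight pair of opposite vortices. It flies between the other vortices and displaces each one that it meets. Its initial position encodes an itinerary that corrects the error for the whole time. In Appendix A we replace the points by vortex patches. Their radius is only a fixed power of the other small parameters, so their energy is negligible. A direct use of Gronwall's inequality, as in \cite{MP}, would require exponentially smaller patches of large energy. The steps are combined in Section \ref{sec:proof}.

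The use of recurrence for steering comes from control theory \cite{Lobry}. Section \ref{sec:shadow} is inspired by chains of near collisions in celestial mechanics \cite{BM} and by blenders \cite{BD,NP}. Fast vortex pairs were used to construct weak solutions in \cite{BCK}.

\section{Pseudo-orbits of point vortices}\label{sec:pseudo}

We identify $\R^2$ with $\C$ and write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean scalar product and norm in $\C^n$. Let $G$ be the solution of $-\Delta G=2\pi(\delta_0-1)$ on $\T^2$ with mean zero, and let $K:=-i\nabla G$. Near zero, $G+\log|z|$ and $K_0:=K-i/\bar z$ are smooth. For a bounded density $\mu$ the field $K*\mu$ has mean zero and vorticity $2\pi(\mu-\int\mu)$, and
\begin{equation}\label{eq:I}
\|K*\mu\|_2^2=2\pi I(\mu),\qquad I(\mu):=\iint G(x-y)\mu(x)\mu(y)\,dx\,dy .
\end{equation}
Point vortices $z_j$ with signs $\Gamma_j=\pm1$ move by
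\[
\dot z_j=X_j(z):=\sum_{l\ne j}\Gamma_lK(z_j-z_l).
\]
This flow preserves the volume, the sum $\sum\Gamma_jz_j$, and $H(z):=\sum_{j<l}\Gamma_j\Gamma_lG(z_j-z_l)$.

In this Section all signs are positive. The flow is then complete, since $G$ is bounded below. For a configuration $Z$ of $n$ points we set $I(Z):=2n^{-2}H(Z)$ and call $\frac1n\sum\delta_{z_j}$ its empirical measure.

\begin{definition}
A Lipschitz curve $Z:[0,T]\to(\T^2)^n$ is a {\em $\Lambda$-pseudo-orbit} if $n,T\le\Lambda$, the mutual distances of the points are at least $1/\Lambda$, and
\[
|\dot Z-X(Z)|\le\frac1n,\qquad\sum_j\dot z_j=0,\qquad|H(Z(t))-H(Z(0))|\le1 .
\]
\end{definition}

Fix smooth positive probability densities $\mu_0,\mu_1$ with $I(\mu_0)=I(\mu_1)=:I_0$. Let $N$ be a large perfect square and let $e^{N^{6/5}}\le T\le e^{N^2}$. In this Section limits are taken as $N\to\infty$ and are uniform in $T$. Constants depend only on $\mu_0$ and $\mu_1$.

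\begin{Prop}\label{prop:pseudo}
There exist $T'=T(1+o(1))$ and an $e^{CN^2}$-pseudo-orbit of $n=N^3$ points on $[0,T'/n]$ such that at its two ends $I(Z)\to I_0$, and the empirical measures converge weakly to $\mu_0$ and $\mu_1$ respectively.
\end{Prop}

We first construct a curve of $N$ points. Set
\[
\sigma:=e^{-N^{1/10}},\qquad\delta_1:=e^{-N^{2/3}},\qquad\delta_2:=e^{-N^{5/4}},
\]
and denote by $\varrho_j$ the distance from $y_j$ to the nearest other point of $y\in(\T^2)^N$.

\begin{Lemma}\label{lem:coarse}
There exist $T'=T(1+o(1))$ and a Lipschitz curve $y:[0,T']\to(\T^2)^N$ such that
\begin{itemize}
\item[(i)] $|\dot y_j-N^{-1}X_j(y)|\le C\sqrt\sigma$ and $\sum\dot y_j=0$;
\item[(ii)] $\varrho_j\ge\delta_2$, and for each $t$ at most $N^{2/3}$ indices $j$ satisfy $\varrho_j(t')\le\delta_1$ for some $t'$ with $|t'-t|\le\delta_1^3$;
\item[(iii)] $I(y(t))\le I_0+o(1)$ uniformly in $t$. At the two ends $I(y)\to I_0$, and the empirical measures converge to $\mu_0$ and $\mu_1$.
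\end{itemize}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lem:coarse}]
Put $\mu_\lambda:=(1-\lambda)\mu_0+\lambda\mu_1$ for $0\le\lambda\le1$. By \eqref{eq:I}, $I(\mu_\lambda)\le I_0$. Following Moser \cite{Moser}, take a diffeomorphism that pushes $dx$ to $\mu_0\,dx$ and compose it with the flow of $\mu_\lambda^{-1}\nabla\Delta^{-1}(\mu_0-\mu_1)$. We obtain diffeomorphisms $\Phi_\lambda$ that push $dx$ to $\mu_\lambda\,dx$ and satisfy $\int\partial_\lambda\Phi_\lambda\,dx=0$.

Let $y^\lambda$ be the image under $\Phi_\lambda$ of the square grid of $N$ points, translated by $O(N^{-1/2})$ so that $\sum y_j^\lambda$ is independent of $\lambda$. Its points are at least $cN^{-1/2}$ apart, and $|\partial_\lambda y_j^\lambda|\le C$. Its empirical measure tends to $\mu_\lambda$, and the Riemann sums $I(y^\lambda)$ tend to $I(\mu_\lambda)$ uniformly in $\lambda$.

\medskip

Consider the flow of $N^{-1}X$ and the polydisc $B$ of radius $\sigma$ around $y^\lambda$. Its volume $v$ is at least $e^{-2N^{11/10}}$. Let $J:=\lceil4/v\rceil$. The points of $B$ that do not return to $B$ at any of the times $1,\dots,J$ form a set with $J$ disjoint images. Its volume is therefore at most $v/4$. We will show that the orbits violating (ii) on $[0,J]$ have volume $o(v)$.

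For the first half of (ii) we argue as in \cite{DP}. Let $\Psi:=\sum_{j\ne k}e^{G(y_j-y_k)/2}$. Since $K\perp\nabla G$, the interaction of $y_j$ and $y_k$ does not contribute to the derivative of the corresponding term. Hence
\[
|\dot\Psi|\le\frac CN\sum_{j,k,l\ \text{distinct}}\dist(y_j,y_k)^{-3/2}\dist(y_j,y_l)^{-1}.
\]
Both $\Psi$ and $|\dot\Psi|$ have integrals at most $CN^2$ over $(\T^2)^N$. By the invariance of the volume, $\int\sup_{[0,J]}\Psi\le CN^2J$. Thus the orbits on which some $\varrho_j$ falls below $\delta_2$ have volume at most $CN^2J\delta_2^{1/2}=o(v)$.

For the second half we claim that on any orbit each point moves by less than $\delta_1/2$ in time $2\delta_1^3$ (cf. \cite{DG}). Since $K$ is odd,
\[
\Big|\frac{d}{dt}\sum_l\varphi(y_l)\Big|=\frac1{2N}\Big|\sum_{k\ne l}\big\langle\nabla\varphi(y_k)-\nabla\varphi(y_l),K(y_k-y_l)\big\rangle\Big|\le CN\|\varphi\|_{C^2}.
\]
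Divide the annulus with radii $\delta_1/4$ and $\delta_1/2$ around the current position of $y_j$ into $N$ annuli of equal width. One of them is empty. Take $\varphi\ge0$ supported in it and equal to one on its middle circle. We see that no point reaches this circle within time $c\delta_1^2N^{-3}$, which proves the claim.

Hence, if the second half of (ii) fails, then at some time in $\delta_1^3\Z\cap[0,J]$ more than $N^{2/3}$ points have a neighbor within distance $2\delta_1$. Either half of them have such a neighbor with a smaller index, or half of them have one with a larger index. Integrating in the variables successively, we bound the volume of these configurations by
\[
2^{N+1}(4\pi N\delta_1^2)^{N^{2/3}/2}\le e^{-N^{4/3}/2}.
\]
After multiplication by the number $O(J\delta_1^{-3})$ of times, this is still $o(v)$.

\medskip

In this way, for each $\lambda$ we obtain an orbit segment of duration between $1$ and $J$ that starts and ends in $B$ and satisfies (ii). Translate it by at most $\sigma$ so that $\sum y_j=\sum y_j^\lambda$. Arrange these segments in order, for $\lambda$ running through the multiples of $1/\lceil1/\sigma\rceil$. The total duration is less than $e^{N^{6/5}}$. Repeat the first segment until the total duration $T'$ lies in $[T,T+J]$.

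At each junction the points jump by $O(\sigma)$, and the jumps add up to zero. Remove the jump by a correction that decreases linearly to zero during the next time interval of length $\sqrt\sigma$. Within time $2\sqrt\sigma$ of a junction all distances are at least $cN^{-1/2}$. Therefore (i) holds, (ii) is preserved, and $I(y)=I(\mu_\lambda)+o(1)$ on the segment with parameter $\lambda$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pseudo}]
We replace $y_j$ by a regular polygon with $M:=N^2$ vertices and variable radius $r_j$. For $j\ge2$ let $S_j:=\{t\,|\,\varrho_j(t)\le\delta_1\}$ and
\[
r_j(t):=\min\big\{\delta_1^4,\ \delta_2^4+\delta_1\dist(t,S_j)\big\}.
\]
Then
\begin{equation}\label{eq:radii}
r_j\le\min(\delta_1,\varrho_j)^4,\qquad|\dot r_j|\le\delta_1 .
\end{equation}
By Lemma \ref{lem:coarse} (ii), $\sum_{j\ge2}\log(1/r_j)\le4N^{5/3}+4N^{23/12}=o(N^2)$.

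The first polygon stores the energy. Define $r_1$ by
\begin{equation}\label{eq:battery}
I(y(t))+\frac{M-1}{MN^2}\sum_{j=1}^N\log\frac1{r_j(t)}=I_0+\varepsilon_N .
\end{equation}
By Lemma \ref{lem:coarse} (iii) we can choose the constants $\varepsilon_N\to0$ so that $r_1\le e^{-N^{3/2}}$ for all $t$. Since $I$ is bounded below, $r_1\ge e^{-CN^2}$. Differentiating \eqref{eq:battery}, we get $|\dot r_1|\le CN^3\delta_2^{-4}r_1$. Hence \eqref{eq:radii} holds also for $j=1$.

Let $Z(t)$ consist of the $n=NM$ points
\[
z_{jm}:=y_j+r_je^{i\vartheta_j+2\pi im/M},\qquad1\le m\le M,\qquad\dot\vartheta_j=\frac{M-1}{2nr_j^2}.
\]
Here $\dot\vartheta_j$ is the angular velocity of a regular polygon under the planar kernel $n^{-1}i/\bar z$. By \eqref{eq:radii}, replacing vertices of two different polygons by their centers changes $K$ and $G$ by $O(\delta_1^2)$. Inside one polygon, $K_0$ and the variation of $G+\log|z|$ are $O(\delta_1^4)$. Therefore each component of $\dot Z-n^{-1}X(Z)$ is $O(\sqrt\sigma)$. Also $\sum\dot z_{jm}=0$.

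The product of the distances from one vertex of the $j$-th polygon to its other vertices is $Mr_j^{M-1}$. So $I(Z)$ differs from the left hand side of \eqref{eq:battery} by a constant that tends to zero and an error $O(\delta_1^2)$. In particular $I(Z)\to I_0$, and $H(Z)$ varies by $O(n^2\delta_1^2)$. It follows that $t\mapsto Z(nt)$ is the required pseudo-orbit.
\end{proof}

\section{Shadowing with the help of a vortex pair}\label{sec:shadow}

We now add to $n$ positive vortices $Z$ a positive vortex $z_+$ and a negative vortex $z_-$, and write $z=(Z,z_+,z_-)$. In order to treat patches later, we allow an additional variable $Y$ in a Banach space. For $d>0$ consider the system for $x=(z,Y)$,
\begin{equation}\label{eq:system}
\dot x=(X(z),0)+R(t,x),\qquad Y(0)=Y_0(z(0)).
\end{equation}
We call it {\em $d$-admissible} if $R$ and $Y_0$ are defined whenever $\|Y\|<1$ and the mutual distances exceed $d^2$, and if they and their first derivatives in $x$ are continuous and bounded by $d^{10}$.

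\begin{Prop}\label{prop:shadow}
There exists $n_0$ with the following property. Let $Z^*$ be a $\Lambda$-pseudo-orbit of $n\ge n_0$ points on $[0,T]$, and let $d:=\Lambda^{-100}$. Then every $d$-admissible system has a solution on $[0,T]$ with $|Z-Z^*|\le\Lambda^{-19}$.
\end{Prop}

In this Section $c$, $C$, and the constants in $\asymp$ and $O(\cdot)$ are absolute. We will choose large constants $L$, $C_1$, $A$, $n_0$ in this order. The symbol $o(1)$ refers to $\Lambda\to\infty$ with $L,C_1,A$ fixed. Put
\[
q:=z_-,\qquad p:=z_--z_+,\qquad b_l:=K(z_l-q+p)-K(z_l-q).
\]
Up to the terms coming from $R$, the equations are
\begin{equation}\label{eq:pair}
\dot q=K(p)+\sum_lK(q-z_l),\qquad\dot p=\sum_lb_l,\qquad\dot z_l=X_l(Z)+b_l .
\end{equation}

\medskip

\noindent{\em The encounter with one vortex:}
We begin with the classical planar problem of the three vortices $z_j,z_+,z_-$ (see \cite{Aref}). Its center $z_j-p$ is fixed. With $y:=q-z_j$ we have
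\[
\dot p=\frac i{\bar p-\bar y}+\frac i{\bar y},\qquad\dot y=\frac i{\bar y-\bar p}+\frac i{\bar p}.
\]
In the region $|y|>|p|$ we use as coordinates the center and $D,\alpha,\rho,\tau$, where
\[
D:=\frac{|p|\,|y|}{|p-y|},\qquad\alpha:=\arg(p-y),\qquad p\bar y=:D^2(\rho+i\tau).
\]
With $P:=\rho^2+\tau^2$ one has $|p-y|^2=D^2P$, $|y|^2+|p|^2=D^2(P+2\rho)$ and $|y|^2-|p|^2=D^2S$, where
\[
S^2=\big((\sqrt P-1)^2+2\rho-1\big)\big((\sqrt P+1)^2+2\rho-1\big).
\]
A direct computation gives
\begin{equation}\label{eq:three}
\dot D=\dot\rho=0,\qquad D^2\dot\tau=-S/P,\qquad D^2\dot\alpha=\rho(P+2\rho)/P^2 .
\end{equation}

\begin{Lemma}\label{lem:scattering}
Let $1/2<\rho\le1$. An orbit that starts at $\tau=L$ reaches $\tau=-L$, with $|p|\asymp D$ and all distances at least $cD$ on the way. The increment $\Theta(\rho)$ of $\alpha$ satisfies $\Theta\to+\infty$ and $\Theta'\to-\infty$ as $\rho\downarrow1/2$.
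\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lem:scattering}]
The first statement follows from $S>0$, \eqref{eq:three}, and $|p|^2|y|^2=D^4P$. Moreover,
\[
\Theta(\rho)=\int_{-L}^L\frac{\rho(P+2\rho)}{PS}\,d\tau .
\]
At $\rho=1/2$ the integrand is singular only at $\tau=\pm\sqrt3/2$. Substitute $v=\sqrt P-1$ near these points. Then $\Theta$ is a smooth function plus $\int f(v,\rho)(v^2+2\rho-1)^{-1/2}dv$, where $f\ge0$ is smooth, compactly supported, and $f(0,1/2)>0$. Hence $\Theta'\le-c/(2\rho-1)$ for $\rho$ near $1/2$.
\end{proof}

\medskip

\noindent{\em One flight:}
Let $x(t,s)$, $s\in[1/2,1]$, be the solution of \eqref{eq:system} with $Z(0)=Z^*(0)$ and with the pair placed at $D=d$, $\alpha=0$, $\rho=s$, $\tau=L$ relative to $z_1$. We measure a variation $\xi$ of $x$ by
\[
\|\xi\|:=\max\big\{|\xi_p|/d,\ |\xi_q|/d,\ \max_l|\xi_{z_l}|/d,\ \|\xi_Y\|\big\}.
\]

\begin{definition}
A compact interval of parameters $s$ is {\em aimed at $j$} if the corresponding solutions exist up to an arrival time, continuous in $s$, at which the following holds in the coordinates relative to $z_j$. One has $D\asymp d$ and $\tau=L$, the values of $\rho$ fill exactly $[1/2,1]$, and $\xi:=\partial_sx$ is non-zero and satisfies
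\begin{equation}\label{eq:cone}
\|\xi\|\le C_1|\partial_\xi\rho| .
\end{equation}
\end{definition}

The initial interval is aimed at $1$ if $C_1$ is large. The constants in $D\asymp d$ do not deteriorate with time. Indeed, $H(z)$ changes by $o(1)$ on $[0,T+1]$, and at an arrival $H(z)=H(Z)+\log D+O(1)$. Since $H(Z^*)$ varies by at most $2$, we get $D\asymp d$ whenever $Z$ is within $\Lambda^{-19}$ of a value of $Z^*$.

Fix $W=Z^*(t_0)$. A {\em lane} from $j$ to $k$ is a segment in $\C$, of length $0<\ell\le10$, from a lift of $w_j$ to a lift of $w_k$. It is {\em free} if $j\ne k$ and all other lifts of points of $W$ are at distance at least $\Lambda^{-9}$ from it.

\begin{Lemma}\label{lem:flight}
Suppose that an interval is aimed at $j$, with arrival times at most $T+1/2$ and with $|Z-W|\le\Lambda^{-20}$ at arrival. Then over this interval the arrival times and the values of $Z$ at arrival vary by at most $\Lambda d$. For any free lane from $j$ to $k$, of length $\ell$ and unit direction $\mathbf t$, there is a subinterval aimed at $k$ such that between the two arrivals
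\begin{itemize}
\item[(i)] the elapsed time is $\asymp\ell d$, $|p|\asymp d$, and $Z$ moves by at most $\Lambda^{13}d$;
\item[(ii)] there is a marked moment at which $ip/|p|=\mathbf t+O(\Lambda^{-12})$. Before it only $z_j$, and after it only $z_k$, comes within distance $\Lambda^{-10}$ of $q$.
\end{itemize}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lem:flight}]
In this proof we measure lengths in units of $d$ and time in units of $d^2$. The lane then has length between $\Lambda^{99}$ and $10\Lambda^{100}$, and clearance $\Lambda^{91}$. At arrival, $|Z-W|\le\Lambda^{80}$.

\medskip

{\em Step 1: the encounter.} While the three vortices are at distances bounded above and below, the system is $o(1)$-close in $C^1$ to \eqref{eq:three} with the remaining variables frozen. In particular $\dot\tau\asymp-1$ and $\dot\rho=o(1)$ at arrival. By \eqref{eq:cone} we may therefore take the arrival value of $\rho$ as the parameter $s$. The derivatives of the arrival time and of the arrival point are then bounded by a constant $C_2=C_2(L,C_1)$. This proves the first statement.

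By Lemma \ref{lem:scattering} we can restrict $s$ to a compact subinterval of $(1/2,1]$, depending only on $L$ and $A$, on which $\Theta'\le-A$ and $\Theta$ changes by $6\pi$. Follow the solutions until $\tau=-L$. The $s$-derivative of the exit point equals $\Theta'\partial_\alpha$ up to an error of norm at most $C_3(L,C_1)$. Thus the exit angles cover an interval of length $4\pi$, and at exit
\begin{equation}\label{eq:exit}
\partial_sx=\Theta'\big(\partial_\alpha+\xi'+\lambda\dot x\big),\qquad\|\xi'\|\le C_3/A,\qquad|\lambda|\le C_4(L,C_1,A).
\end{equation}
The last term accounts for the variation of the exit time. For each $s$ we now count time from the exit.

\medskip

{\em Step 2: the path of the pair.} Use the lifts of $z_j,z_k$ near the ends of the lane, and set
\[
m:=|q-z_j|^{-1}+|q-z_k|^{-1}+\Lambda^{-89}.
\]
As long as $|p-p(0)|\le|p(0)|/10$, $m\le C/L$, and all other lifts are at distance at least $\Lambda^{90}$ from $q$, equations \eqref{eq:pair} give
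\begin{equation}\label{eq:C0}
|\dot q-i/\bar p|+|\dot z_l|\le Cm,\qquad|\dot p|\le Cm^2 .
\end{equation}
At exit $|q-z_j|\asymp L$, and both $q-z_j$ and $ip$ have argument $\alpha+\pi+O(1/L)$. By continuity, \eqref{eq:C0} holds up to the marked moment $t_*:=\Lambda^{98}$, with $|q-z_j|\asymp L+t$ and $p=p(0)+O(1/L)$. Hence we can pass to a subinterval on which the angle from $\mathbf t$ to $ip(t_*)$ fills exactly $[-\Lambda^{-12},\Lambda^{-12}]$.

From now on $y,D,\rho,\tau$ refer to $z_k$. Continue the solution as long as $\tau\ge L$, $|p-p(0)|\le|p(0)|/10$, and $q$ is within $\Lambda^{90}$ of the lane. Call the final time $t_1$. Then $t_1\le C\Lambda^{100}$ and $|y|\ge cL$. On $[t_*,t_1]$ we have $|\dot D|\le Cm^2$ and $\frac d{dt}(p\bar y)=-i+O(m+|y|m^2)$, so that $\dot\tau\asymp-1$. It follows that on $[0,t_1]$,
\begin{equation}\label{eq:m}
m\le C(L+t)^{-1}+C(L+t_1-t)^{-1}+C\Lambda^{-89}.
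\end{equation}
Integrating \eqref{eq:C0}, we find that $p=p(0)+O(1/L)$, that each $z_l$ moves by $O(\Lambda^{11})$, and that
\[
|p(t)-p(t_*)|\le\frac C{L+t}+\frac C{L+t_1-t}+C\Lambda^{-78},\qquad q(t)=z_j(0)+\frac{it}{\overline{p(t_*)}}+O(\Lambda^{22}).
\]
Since $\tau>0$, the vortex $z_k$ is still ahead of the pair. Hence $q$ stays within $C\Lambda^{88}$ of the lane. The only condition that can stop the solution is therefore $\tau(t_1)=L$, and $t_1$ is continuous in $s$.

For the two extreme angles the pair passes on opposite sides of $z_k$, at distance at least $c\Lambda^{87}$. So $\rho(t_1)$ takes large values of both signs, and we can pass to a subinterval on which it fills exactly $[1/2,1]$. Items (i) and (ii) hold on this subinterval. It remains to prove \eqref{eq:cone}.

\medskip

{\em Step 3: the variations.} By \eqref{eq:pair}, any solution $\xi$ of the linearized system satisfies
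\begin{equation}\label{eq:C1}
\begin{gathered}
\big|\dot\xi_q+i\bar\xi_p/\bar p^2\big|+|\dot\xi_{z_l}|+\|\dot\xi_Y\|\le Cm^2(1+\|\xi\|),\\
|\dot\xi_p|\le Cm^2|\xi_p|+Cm^3(1+\|\xi\|).
\end{gathered}
\end{equation}
Let $\xi$ be any function that satisfies \eqref{eq:C1}, with $\|\xi(0)\|\le CL$ and $|\xi_p(0)|\le C$. Put $B:=1+\sup_{[0,t_1]}\|\xi\|/(L+t)$. By \eqref{eq:m}, $\int m^2dt\le C/L$, and Gronwall's inequality gives
\[
|\xi_p(t)-\xi_p(0)|\le CB\Big(\frac1L+\frac{L+t}{(L+t_1-t)^2}\Big).
\]
Integrating once more, we obtain
\[
\xi_q(t)=\xi_q(0)-it\,\overline{\xi_p(0)}\big/\overline{p(0)}^2+O\big(B(L+t)/L\big),
\]
while $\xi_{z_l}$ and $\xi_Y$ change by $O(B(L+t)/L)$. Hence $B\le C+CB/L$. For large $L$ this yields $B\le C$, and so $\|\xi(t_1)\|\le Ct_1$.

We apply this to the three terms in \eqref{eq:exit}. The vector $\partial_\alpha$ is a rotation, so it has $\xi_p(0)=ip(0)$. For the corresponding solution, at time $t_1$,
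\[
p\bar\xi_q=-t_1+O(t_1/L),\qquad\xi_p=O(t_1/L^2),\qquad\xi_{z_k}=O(t_1/L).
\]
Since $|y|\asymp L$, we also have $\partial_\xi D=O(t_1/L)$. The identity $D^2\rho=\re(p\bar y)$ now gives $|\partial_\xi\rho|\ge ct_1$.

The term $\xi'$ contributes at most $CC_3t_1/A$ to the norm and $CLC_3t_1/A$ to the variation of $\rho$. Finally, let $\xi(0)=\dot x(0)$. The field $(X,0)$ solves the linearized system up to $O(d^{10})$, so $d^{-5}(\xi-(X,0))$ satisfies \eqref{eq:C1}. Hence $\|\xi(t_1)\|\le C$, and the last term in \eqref{eq:exit} contributes $o(t_1)$. Thus \eqref{eq:cone} holds at time $t_1$ with an absolute constant, provided that $A$ and then $n_0$ are large.
\end{proof}

\medskip

\noindent{\em The choice of the itinerary:}
For a unit vector $e\in\C^n$ and a lane from $j$ to $k$ define its {\em gain} $g:=\langle e_j-e_k,i\mathbf t\rangle/\ell$. The gain does not change when the lane is reversed.

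\begin{Lemma}\label{lem:lanes}
Any two indices are joined by a chain of fewer than $n$ free lanes. If $|e|=1$ and $|\sum e_l|\le1/2$, then there is a free lane with $g\ge cn^{-1/2}$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lem:lanes}]
Suppose that a third lift lies within $\Lambda^{-9}$ of a lane. It splits the lane into two lanes, each shorter than the original one by at least $1/(2\Lambda)$. Their directions are $\mathbf t+O(\Lambda^{-8})$, and $\ell_1+\ell_2=\ell+O(\Lambda^{-17})$. In particular, the edges of a minimal spanning tree of $W$ in $\T^2$ are free. This proves the first statement.

There are $j,k$ with $|e_j-e_k|\ge\frac12n^{-1/2}$. A suitable choice of the lifts gives a lane with $g\ge cn^{-1/2}$. Now maximize $g-\ell/\Lambda$ over all lanes. The maximizer still has $g\ge cn^{-1/2}$, and in particular $j\ne k$. If it could be split as above, then $\ell_1g_1+\ell_2g_2=\ell g+O(\Lambda^{-8})$. One of the parts would then have gain at least $g-C\Lambda^{-7}$, contrary to maximality.
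\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
Let $\mathcal E:=Z-Z^*$ and $h:=\Lambda^{-40}$. We proceed in rounds. A round starts with an interval aimed at some index, and with $|\mathcal E|\le2\Lambda^{-21}$ at arrival. Choose one parameter in this interval. Let $t_0$ be its arrival time, $\mathcal E_0$ its error, and $W:=Z^*(t_0)$.

If $|\mathcal E_0|\ge\Lambda^{-21}$, put $e:=\mathcal E_0/|\mathcal E_0|$. The quantity $\sum z_l-p$ is conserved up to the terms from $R$, and $\sum z_l^*$ is constant. Hence $\sum\mathcal E_l=O(d)$, and Lemma \ref{lem:lanes} provides a free lane with $g\ge cn^{-1/2}$. If $|\mathcal E_0|<\Lambda^{-21}$, take any free lane. Let $\ell$ be the length of the chosen lane. The round consists of fewer than $n$ flights that bring the pair to this lane, followed by $F:=\lceil h/(\ell d)\rceil\le C\Lambda h/d$ flights back and forth along it.

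We construct the flights successively by Lemma \ref{lem:flight}. In one flight, the terms $b_l$ of the vortices at distance at least $\Lambda^{-10}$ from $q$ have total integral $O(\Lambda^{21}d^2)$. By \eqref{eq:pair} and Lemma \ref{lem:flight} (ii), the integral of the one remaining term equals the increment of $p$, with the same error. Denote by $\mathbf 1_j$ the $j$-th coordinate vector, and by $p_*$ the value of $p$ at the marked moment. The values of $p$ at intermediate arrivals cancel, so up to any arrival in the round,
\begin{equation}\label{eq:impulse}
\int b\,dt=\sum_{\text{flights }j\to k}p_*(\mathbf 1_j-\mathbf 1_k)+O(\Lambda^{-50}h).
\end{equation}
In particular $|\int b\,dt|\le C\Lambda h$. Since $|X(Z)|\le C\Lambda^3$, the configuration $Z$ moves by at most $C\Lambda^3h$. So Lemma \ref{lem:flight} remains applicable, the round has duration $\asymp h$, and $|\mathcal E|\le\Lambda^{-19}$ during the round for $t\le T$.

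Consider a round that ends before $T$. We have
\[
|\dot{\mathcal E}-b|\le C\Lambda^3|\mathcal E|+1/n+\Lambda d^{10}\le2/n .
\]
Hence the final error $\mathcal E_1$ satisfies $|\mathcal E_1-\mathcal E_0|\le C\Lambda h$. This gives $|\mathcal E_1|\le2\Lambda^{-21}$ if $|\mathcal E_0|<\Lambda^{-21}$. In the other case, each of the $F$ flights has
\[
\langle e_j-e_k,p_*\rangle=-|p_*|\big(\ell g+O(\Lambda^{-12})\big)\le-c\,\ell d\,n^{-1/2}.
\]
The other flights contribute $O(nd)$ to \eqref{eq:impulse}. For large $n$ we get $\langle e,\mathcal E_1-\mathcal E_0\rangle\le-chn^{-1/2}$, and therefore
\[
|\mathcal E_1|\le|\mathcal E_0|-chn^{-1/2}+C\Lambda^{21}(\Lambda h)^2\le|\mathcal E_0| .
\]
So the next round can start. After finitely many rounds one of the solutions has passed time $T$.
\end{proof}

\section{Mixing of the Euler flow}\label{sec:proof}

We use Yudovich's theorem \cite{Yud,MB}: initial data with bounded vorticity have a unique global solution in this class. The solution is log-Lipschitz, conserves energy and momentum, and transports its vorticity. We also need the following standard stability property.

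\begin{Lemma}\label{lem:stability}
Let $u$ be a solution with bounded vorticity and mean zero, and let $E>\|u\|_2^2$. Then there are smooth solutions $u_k$ in $\Sigma_{0,E}$ with $\|u_k(t)-u(t)\|_2^2\to E-\|u\|_2^2$ for each $t$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lem:stability}]
Let $\chi_k$ be a sequence of mollifiers and put $u_k(0):=(u(0)+g_kK)*\chi_k$. Since $K\notin L^2$, we can choose constants $g_k\to0$ so that $\|u_k(0)\|_2^2=E$. Then $\curl u_k(0)\to\curl u(0)$ in $L^1$.

Let $f_k(t)$ be the $L^1$-distance between the flow maps of $u_k$ and $u$, and let $\omega(r):=r(1+|\log r|)$. We have $\|K(\cdot+y)-K\|_{L^1}\le C\omega(|y|)$. By the transport of vorticity and Jensen's inequality, $\|u_k-u\|_{L^1}\le o(1)+C_u\omega(f_k)$. Since $u$ is log-Lipschitz, $\dot f_k$ obeys a bound of the same form. Osgood's lemma gives $f_k\to0$. Thus $u_k(t)\to u(t)$ in $L^1$, and hence weakly in $L^2$, which implies the Lemma.
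\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $v$ is a solution, then so is $c+v(t,x-ct)$. The translates of $u_1$ form a compact set in $L^2$. Hence it is enough to treat $c=0$, and we may assume that $E>0$.

Approximate $u_0,u_1$ by smooth fields with a common energy slightly less than $E$. By Lemma \ref{lem:stability}, it then suffices to prove the two inequalities of the Theorem for smooth $u_0,u_1$, by a mean zero solution with bounded vorticity and with no condition on its energy. Using the symmetry $u\mapsto\lambda u(\lambda t)$, we may assume that $\mu_\iota:=1+\curl u_\iota/2\pi$ is positive for $\iota=0,1$. Then $u_\iota=K*\mu_\iota$ and $I(\mu_0)=I(\mu_1)=I_0$.

For every large $T$ there is a perfect square $N$ with $e^{N^{6/5}}\le T\le e^{N^2}$. Let $Z^*$ be the pseudo-orbit of Proposition \ref{prop:pseudo}, with $n=N^3$ and $\Lambda=e^{CN^2}$. Apply Proposition \ref{prop:shadow} to the admissible system given by Proposition \ref{prop:patches} in Appendix A. After rescaling time by $n$, we obtain a solution of \eqref{eq:euler} on $[0,T']$,
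\[
u(t)=K*\nu(t),\qquad\nu=\frac1n\sum_j\frac{\Gamma_j}{\pi a^2}\,1_{D_j},\qquad\log\frac1a\le CN^2 .
\]
Here the sum has $n+2$ terms, each $D_j$ has area $\pi a^2$, and for $j\le n$ the set $D_j$ lies within $2\Lambda^{-19}$ of $z_j^*$. In particular, $\nu(0)\to\mu_0$ and $\nu(T')\to\mu_1$ in the sense of distributions as $T\to\infty$.

Expand $I(\nu)$ as a double sum. The terms with distinct indices $j,l\le n$ give $I(Z^*)+O(\Lambda^{-18})$. There are $O(n)$ other terms, and each is $O(n^{-2}\log(1/a))$. Hence at both ends,
\[
I(\nu)=I(Z^*)+O(N^2/n)\to I_0 .
\]
By \eqref{eq:I}, the norms of $u(0)$ and $u(T')$ converge to those of their weak limits $u_0$ and $u_1$. The convergence is therefore strong in $L^2$. Finally, replace $u$ by $\lambda u(\lambda t)$ with $\lambda=T'/T\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:main} and Corollary \ref{coro:ap}]
For (i), choose $u_1$ on the same level set and outside the compact set of translates of $u_0$. For (ii), Theorem \ref{th:main} and continuity show that the value of the functional at $u_1$ is at most its value at $u_0$. The two fields can then be interchanged.

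For (iii), add $\chi(t)(u_0-u(0))+\chi(T-t)(u_1-u(T))$ to the solution of Theorem \ref{th:main}, where $\chi$ decreases smoothly from $1$ to $0$ on a short interval. The resulting field solves the equation with a smooth force $f$. As the interval shrinks, $\int\|f\|_2\,dt$ tends to $\|u_0-u(0)\|_2+\|u_1-u(T)\|_2$.

For Corollary \ref{coro:ap}, approximate both fields in the averaged energy norm by divergence free trigonometric polynomials with equal means and energies. These have a common square lattice of periods, so Theorem \ref{th:main} applies after a dilation.
\end{proof}

\section{Appendix A: From point vortices to vortex patches}

\begin{Prop}\label{prop:patches}
There is an absolute constant $C_0$ with the following property. Let $d$ be small, $a:=d^{C_0}$, and let at most $1/d$ signs $\Gamma_j$ be given. Then there is a $d$-admissible system \eqref{eq:system} such that each of its solutions gives a solution of \eqref{eq:euler} of the form
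\begin{equation}\label{eq:patch}
u=\sum_j\frac{\Gamma_j}{\pi a^2}\,K*1_{D_j(t)},
\end{equation}
where $D_j(t)$ has area $\pi a^2$ and lies within $2a$ of $z_j(t)$.
\end{Prop}

We treat the motion of the boundaries as an ordinary differential equation in a Banach space (cf. \cite[Chapter 8]{MB}), and average over their fast rotation. Let $\W$ be the algebra of complex functions on the circle with norm $\|w\|:=\sum(1+|m|)|\hat w_m|$, regarded as a real Banach space. For $\|w\|<1$ the curve $\zeta:=e^{i\theta}+w$ bounds a domain $\Omega_w$. Its self-induced velocity is
\[
F(w)(\theta):=\frac i\pi\int_{\Omega_w}\frac{dy}{\overline{\zeta(\theta)}-\bar y}=-\frac1{2\pi}\int_0^{2\pi}\log|\zeta(\theta)-\zeta(\theta')|^2\,\zeta'(\theta')\,d\theta' .
\]

\begin{Lemma}\label{lem:F}
The map $F$ is real analytic from a neighborhood of zero in $\W$ to $\W$. One has $F(w)=i\zeta+\A w+\mathcal Q(w)$, where $\mathcal Q(w)=O(\|w\|^2)$,
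\[
\A w=-i\sum_{m\le0}\big(\hat w_m+\overline{\hat w_{2-m}}\big)e^{im\theta},\qquad\mathcal Q(\mu e^{-i\theta})=-i|\mu|^2e^{i\theta}.
\]
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lem:F}]
Put $Qw:=(w(\theta)-w(\theta'))/(e^{i\theta}-e^{i\theta'})$. The kernel equals $\log|e^{i\theta}-e^{i\theta'}|^2+2\re\log(1+Qw)$. The first term acts on $\zeta$ as the Fourier multiplier $i\operatorname{sgn}m$. We expand the second term in powers of $Qw$.

The function $Qe^{im\theta}$ is a sum of $|m|$ monomials $\pm e^{ik\theta+il\theta'}$ with distinct $l$ and with $|k|,|l|\le|m|$. Take a product of $r$ such factors with indices $m_1,\dots,m_r\ne0$, and integrate it or its conjugate against $e^{im_0\theta'}$. At most $\prod|m_j|/\max|m_j|$ monomials survive, and their frequencies are at most $r\max|m_j|$. So the result has norm at most $Cr\prod|m_j|$, and the series converges in $\W$. Its linear terms give $\A$.

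The last formula is Kirchhoff's: the velocity inside the ellipse $\zeta=e^{i\theta}+\mu e^{-i\theta}$ is $iz-i\mu\bar z$.
\end{proof}

Let $\pi_0(w):=\hat w_0+\overline{\hat w_2}$, $\W_0:=\ker\pi_0$, and $\Pi w:=w-\pi_0(w)$. Then $\W_0$ is the direct sum of the kernel of $\A$ and the space $\W_-$ spanned by the modes $m\le-1$. On $\W_-$ one has $\A=-i$. In particular, $e^{s\A}$ is $2\pi$-periodic on $\W_0$. For $b\in\C$ and $W\in\W_0$ define
\[
\mathcal L(b,W):=\Pi\big[b\overline W+D^2F(0)(ibe^{-i\theta},W)\big].
\]

\begin{Lemma}\label{lem:average}
The operator $\mathcal M(s,b)W:=e^{-s\A}\mathcal L(e^{-2is}b,e^{s\A}W)$ has mean zero in $s$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lem:average}]
The first argument of $\mathcal L$ contributes a factor $e^{\mp2is}$, the second argument contributes $1$ or $e^{\mp is}$, and $e^{-s\A}$ contributes $1$ or $e^{is}$. So the mean is the part of $\mathcal L$ that maps $\W_-$ to $\W_-$ and is complex linear in $b$ and antilinear in $W$.

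Both $F$ and $\Pi$ commute with the rotations $T_\gamma w:=e^{i\gamma}w(\cdot-\gamma)$. Hence $T_\gamma\mathcal L(b,W)=\mathcal L(e^{2i\gamma}b,T_\gamma W)$. The rotation $T_\gamma$ multiplies each mode in $\W_-$ by $e^{ik\gamma}$ with $k\ge2$. The image of such a mode under the mean is multiplied by $e^{i(2-k)\gamma}$. Since $2-k\le0$ and this image lies in $\W_-$, it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:patches}]
We write $O(a^k)$ for a term that is bounded by $a^kd^{-C}$, together with its first derivatives in the state variables, with an absolute constant $C$. Parametrize $\partial D_j$ by fluid particles as $z_j+ae^{i\phi_j}(e^{i\theta}+w_j)$ with $w_j\in\W_0$.

The planar kernel and the $j$-th patch contribute $\Gamma_ja^{-1}e^{i\phi_j}F(w_j)$ to the velocity of $\partial D_j$. In the remaining terms of \eqref{eq:patch} we replace $\pi a^2$ by the actual area of the corresponding patch. The total velocity is still divergence free. Hence the areas are conserved, and this change has no effect if they equal $\pi a^2$ initially.

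The functions $K+i\pi z$ and $K_0+i\pi z$ are antiholomorphic. By the mean value property, the remaining terms at the point $z_j+x$ are
\[
X_j(z)+i\beta x+\sum_{k\ge1}B_k(z)\bar x^k+O\big(a\max_l\|w_l\|\big),\qquad\beta:=-\pi\sum_l\Gamma_l .
\]
The error is analytic in $x$ for $|x|<d^2/2$, so its non-constant part gains a factor $a$ on $\partial D_j$.

We now omit the index $j$, put $b_k:=B_ke^{-i(k+1)\phi}$, and prescribe
\[
\dot\phi=\Gamma a^{-2}+\beta-2\Gamma a^2|B_1|^2 .
\]
In the region where all $w_l=O(a^2)$, the boundary moves with the fluid if
\begin{equation}\label{eq:w}
\dot w=\Pi\mathcal V,\qquad\dot z=X+ae^{i\phi}\pi_0(\mathcal V)+O(a^3),
\end{equation}
where
\[
\mathcal V=\Gamma a^{-2}\big(\A w+\mathcal Q(w)\big)+2i\Gamma a^2|B_1|^2\zeta+\sum_{k=1}^3a^{k-1}b_k\bar\zeta^k+O(a^3).
\]
Since $\pi_0(\A w)=0$, we have $\dot z=X+O(a)$.

Let $B_1'$ be the derivative of $B_1$ along $X$, and define
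\[
w^\circ:=\sum_{k=1}^3\frac{i\Gamma}k\,a^{k+1}b_ke^{-ik\theta}+a^4(B_1'-2i\beta B_1)e^{-2i\phi}e^{-i\theta}.
\]
This function satisfies the first equation in \eqref{eq:w} up to $O(a^3)$. Indeed, to this accuracy its coefficients $\mu_k$ of $e^{-ik\theta}$ solve $\dot\mu_k=-i\Gamma a^{-2}\mu_k+a^{k-1}b_k$. The only other terms of order $a^2$ are multiples of $e^{i\theta}$. By Lemma \ref{lem:F} their sum has the coefficient
\[
-i\Gamma a^{-2}|\mu_1|^2+2i\Gamma a^2|B_1|^2+b_1\bar\mu_1=O(a^4).
\]

Now write $w=w^\circ+a^{5/2}W$ with $\|W\|\le C$, and $\phi=s+\beta t+\psi$ with $s:=\Gamma t/a^2$. Then $\dot\psi=O(a^2)$ and
\[
\dot W=\Gamma a^{-2}\A W+\mathcal L(e^{-2is}b,W)+O(a^{1/2}),\qquad b:=B_1e^{-2i(\beta t+\psi)} .
\]
By Lemma \ref{lem:average}, the operator $\mathcal N(s,b):=\int_0^s\mathcal M(s',b)\,ds'$ is periodic in $s$. Since $\dot b=O(1)$, the substitution
\[
W=e^{s\A}\big(V+\Gamma a^2\mathcal N(s,b)V\big)
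\]
gives $\dot V=O(a^{1/2})$.

Let $Y:=(\psi_j,V_j)_j$, with the maximum norm. We have obtained a system of the form \eqref{eq:system} with $R=O(a^{1/2})$. The area of $\Omega_w$ is $\pi\sum m|\hat\zeta_m|^2$. Therefore the initial areas equal $\pi a^2$ if we take $\psi_j=0$ and $V_j=v_j(z)e^{i\theta}$ with a suitable real $v_j=O(a^{3/2})$. This defines $Y_0$.

For large $C_0$ the system is $d$-admissible. Along its solutions the domains $D_j$ are transported by the field \eqref{eq:patch}, which is therefore a solution of \eqref{eq:euler} with bounded vorticity.
\end{proof}

\end{document}
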